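\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\dot W^{s,p}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fp}[1]{^{\langle #1\rangle}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title[Sharp fractional Sobolev inequalities with a remainder]{Sharp fractional Sobolev inequalities with a~remainder for $\boldsymbol{1<p<2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove sharp quantitative stability of the fractional Sobolev and Hardy--Sobolev inequalities in $\W(\R^d)$ for $1<p<2$. The remainder bounds the deficit from both sides. The main step is the nondegeneracy of all extremals, for which no formula is known.
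\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the fractional Sobolev inequality and its Hardy-type perturbations. Let $d\geq1$, $0<s<1$, $1<p<d/s$ and $p^*=dp/(d-sp)$. We write
\[
\delta u=u(x)-u(y),\qquad d\kappa=\frac{dy\,dx}{|x-y|^{d+sp}},\qquad [u]^p=\iint_{\R^d\times\R^d}|\delta u|^p\,d\kappa,
\]
and denote by $\W$ the space of real-valued $u\in L^{p^*}(\R^d)$ with $[u]<\infty$. The inequalities in question are
\begin{equation}\label{HS}
[u]^p-\mu\int_{\R^d}\frac{|u|^p}{|x|^{sp}}\,dx\geq S\left(\int_{\R^d}\frac{|u|^q}{|x|^{\alpha}}\,dx\right)^{p/q},\qquad q=\frac{p(d-\alpha)}{d-sp}.
\end{equation}
Here $0\leq\alpha<sp$ and $0\leq\mu<\mathcal C$, where $\mathcal C$ is the sharp fractional Hardy constant, and $S$ is the largest possible constant. The Sobolev inequality is the case $\alpha=\mu=0$. We write \eqref{HS} as $E[u]\geq S\,N[u]^p$ and define the \emph{deficit} and the set of \emph{extremals} by
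\[
D[u]=E[u]-S\,N[u]^p,\qquad \M=\{u\in\W: D[u]=0\}.
\]

Brezis and Lieb \cite{BL85} asked whether the deficit in the classical Sobolev inequality controls the distance to the extremals. For $p=2$ this was proved by Bianchi and Egnell \cite{BE}. After the works \cite{CFMP,FN}, the optimal power of the distance for all $1<p<d$ was found by Figalli and Zhang \cite{FZ}. In the fractional case with $p=2$, the question was settled by Chen, Frank and Weth \cite{CFW}; see \cite{MN,DGK} for nondegeneracy and stability with weights.

Much less is known for $0<s<1$ and $p\neq2$. For Hardy's inequality, which is the endpoint $\alpha=sp$, remainders were obtained by Frank and Seiringer \cite{FS} for $p\geq2$ and by Dyda and Kijaczko \cite{DK} for $1<p<2$; see \cite{BGS,BKS} for later developments. Those results use an explicit ground state. For \eqref{HS}, the existence and asymptotics of extremals were studied in \cite{BMS,MM}, and the asymptotics with a Hardy potential in \cite{LSW}. However, there is no formula for the extremals, and the extension method used in \cite{FLS,MN} to analyse the second variation is specific to $p=2$. To our knowledge, neither nondegeneracy nor stability with any power of the distance has been established for these exponents.

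Our goal is to prove both, with the optimal remainder, for $1<p<2$. This range of $p$ is assumed from now on. There is no further restriction on $d,s,\alpha,\mu$.

\subsection{Ground state representation and nondegeneracy}

By a \emph{symmetry} we mean a map $u\mapsto c\,u(\lambda\,\cdot+x_0)$ with $c\neq0$ and $\lambda>0$, where $x_0=0$ unless $\alpha=\mu=0$. A \emph{ground state} is an extremal $U$ which is positive, radial, strictly decreasing and satisfies $N[U]=1$. Every nonzero extremal is the image of a ground state under a symmetry, see Lemma~\ref{lem:gs}. With a ground state we associate the probability measure
\[
d\nu=U^q|x|^{-\alpha}\,dx.
\]
Put $a\fp{k}=|a|^k\sgn a$. The representation of Frank and Seiringer \cite{FS}, taken at $U$, reads
\begin{equation}\label{gsr}
E[Uv]=S\int|v|^p\,d\nu+R[v],\qquad R[v]=\iint\Big(|\delta(Uv)|^p-(\delta U)\fp{p-1}\,\delta(U|v|^p)\Big)d\kappa.
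\end{equation}
The quadratic part of $R$ at $v=1$ is a multiple of
\[
Q[f]=\iint U(x)U(y)\,|\delta U|^{p-2}(\delta f)^2\,d\kappa\in[0,\infty].
\]
Let $T_U$ be the span of the distributions $U$ and $x\cdot\nabla U$, together with $\partial_1U,\dots,\partial_dU$ if $\alpha=\mu=0$.

\begin{thm}[\textbf{Nondegeneracy of extremals}]\label{thm:nondeg}
For every ground state $U$ and every $f\in L^2(\nu)$,
\begin{equation}\label{H}
H[f]:=(p-1)\,Q[f]-(q-p)\,S\,\Var_\nu f\geq0,
\end{equation}
where $\Var_\nu f=\int f^2d\nu-(\int f\,d\nu)^2$. Moreover,
\[
\{Uf:\ f\in L^2(\nu),\ H[f]=0\}=T_U.
\]
\end{thm}

\subsection{The optimal remainder}

For $u,V\in\W$ let
\[
\B[u,V]=\iint\big(|\delta u|+|\delta V|\big)^{p-2}\,(\delta u-\delta V)^2\,d\kappa,
\]
where the integrand is $0$ if $\delta u=\delta V=0$. Let $\dist(u,\M)=\inf_{V\in\M}[u-V]$. The following is our main result.

\begin{thm}[\textbf{Sharp fractional Sobolev inequality with a remainder}]\label{thm:main}
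There are $c=c(d,s,p,\alpha,\mu)>0$ and $C=C(p)$ such that for all $u\in\W$,
\begin{equation}\label{main1}
c\inf_{V\in\M}\B[u,V]\leq D[u]\leq C\inf_{V\in\M}\B[u,V].
\end{equation}
In particular, for $u\neq0$,
\begin{equation}\label{main2}
\frac{D[u]}{[u]^p}\geq 3^{p-2}c\left(\frac{\dist(u,\M)}{[u]}\right)^2.
\end{equation}
The exponent $2$ cannot be lowered, whatever the constant. Furthermore, $\M$ consists of finitely many orbits of the group of symmetries.
\end{thm}

\begin{rem}
The proof follows the scheme of \cite{BE}, and expansions in terms of quantities like $\B$ appear in \cite{FZ}. Two ingredients make up for the lack of a formula for $U$. The first is the identity \eqref{key}. It shows that on radial functions $H$ has a Perron--Frobenius structure, once $f$ is replaced by the difference between its mean over a ball and its value on the boundary of that ball. The second is a contraction property of $R$, which gives the required compactness (Lemma~\ref{lem:coer}). Theorems~\ref{thm:nondeg} and~\ref{thm:main} use no regularity or decay estimates for $U$.
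\end{rem}

\begin{rem}
The constant $c$ comes from a compactness argument and is not explicit. Our method does not cover $p>2$. Among other things, the monotonicity of the kernel \eqref{J} is then lost.
\end{rem}

\subsection{Applications: approximate solutions and sets of finite measure}

The Euler--Lagrange equation of \eqref{HS} is $D'[u]=0$. For $\mu=0$ it is the critical equation for the fractional $p$-Laplacian, since
\[
\tfrac1p\langle D'[u],\varphi\rangle=\iint(\delta u)\fp{p-1}\delta\varphi\,d\kappa-S\,N[u]^{p-q}\int\frac{u\fp{q-1}\varphi}{|x|^\alpha}\,dx.
\]
Local counterparts of the next result are proved in \cite{CFM,LZ}.

\begin{thm}[\textbf{Stability for the critical equation}]\label{thm:eq}
Let $\mu=0$. There are $\eps_0,C>0$ such that every $u\in\W\setminus\{0\}$ with $D[u]\leq\eps_0[u]^p$ satisfies
\[
\dist(u,\M)\leq C\,[u]^{2-p}\,\|D'[u]\|_{(\W)^*}.
\]
\end{thm}

We also obtain a weak-norm remainder, which for $p=2$ goes back to \cite{BL85} and \cite{CFW}. Its proof uses \eqref{main1} rather than \eqref{main2}. Let $\|u\|_{r,\infty}=\sup_{t>0}t\,|\{|u|>t\}|^{1/r}$.

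\begin{thm}[\textbf{Fractional Brezis--Lieb inequality}]\label{thm:BL}
Let $\alpha=\mu=0$ and $r=d(p-1)/(d-sp)$. There is $c=c(d,s,p)>0$ such that
\[
[u]^p-S\|u\|_{p^*}^p\geq c\,|\Omega|^{-1/r}\,\|u\|_{r,\infty}^p
\]
whenever $u\in\W$ vanishes outside a set $\Omega$ with $0<|\Omega|<\infty$.
\end{thm}

\section{Constants and extremals}

We write $X\asymp Y$ if $X/Y$ lies between two positive constants. A symmetry preserves $\M$ and multiplies $[\,\cdot\,]^p$, $E$, $N^p$, $D$ and $\B$ by the same factor. The space $C_c^\infty(\R^d)$ is dense in $\W$, and bounded sequences in $\W$ have subsequences converging a.e.\ and in $L^1_{loc}$.

We use the following known facts. By \cite[Theorem 1.1]{FS}, $[u]^p\geq\mathcal C\int|u|^p|x|^{-sp}dx$, so
\begin{equation}\label{equiv}
(1-\mu/\mathcal C)[u]^p\leq E[u]\leq[u]^p.
\end{equation}
Let $u^*$ be the symmetric decreasing rearrangement of $|u|$. Then $[u^*]\leq[u]$, with equality only if $\pm u$ is a translate of $u^*$ \cite[Theorem A.1]{FS}. For $\theta>0$, the integral $\int|u|^r|x|^{-\theta}dx$ strictly increases under rearrangement unless $|u|=u^*$ \cite[Theorem 3.4]{LL}.

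Put $\gamma=(d-sp)/p$. Since $\alpha+\gamma(q-p)=sp$, we have
\begin{equation}\label{refined}
N[u]^q\leq N[u^*]^q\leq\mathcal C^{-1}[u]^p\,\sup_x\big(|x|^\gamma u^*(x)\big)^{q-p}.
\end{equation}
As $|x|^\gamma u^*(x)\leq C\|u\|_{p^*}\leq C'[u]$, this shows that $S>0$.

Let $k(r,\rho)=k(\rho,r)$ be the mean of $|x-y|^{-d-sp}$ over $|x|=r$, $|y|=\rho$. The function $|x|^{-d-sp}$ is strictly subharmonic away from $0$, and $k(r,\rho)=\rho^{-d-sp}k(r/\rho,1)$. Therefore
\begin{equation}\label{k}
\text{for $r<\rho$,\quad $k(r,\rho)$ is strictly increasing in $r$ and strictly decreasing in $\rho$.}
\end{equation}

\begin{lem}\label{lem:gs}
Every nonzero extremal is the image of a ground state under a symmetry. A ground state satisfies
\begin{equation}\label{EL}
\iint(\delta U)\fp{p-1}\delta\varphi\,d\kappa=\int\left(\mu\frac{U^{p-1}}{|x|^{sp}}+S\frac{U^{q-1}}{|x|^\alpha}\right)\varphi\,dx,\qquad\varphi\in\W.
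\end{equation}
\end{lem}

\begin{proof}
By the equality cases above, we may apply a symmetry so that $U=U^*$ and $N[U]=1$. Then \eqref{EL} is the Euler--Lagrange equation.

Suppose that $U$ equals a constant $t\geq0$ on an open annulus. Testing with functions supported there, we get for a.e.\ $x$ in the annulus
\[
2\int\frac{(t-U(y))\fp{p-1}}{|x-y|^{d+sp}}\,dy=\mu\frac{t^{p-1}}{|x|^{sp}}+S\frac{t^{q-1}}{|x|^\alpha}.
\]
The numerator on the left is nonpositive for $y$ on the inner side of the annulus, nonnegative on the outer side, and not identically zero. By \eqref{k}, the left side is strictly increasing in $|x|$. The right side is nonincreasing, a contradiction. Thus $U$ is strictly decreasing, and hence positive.
\end{proof}

The next lemma is of a standard concentration-compactness type, compare \cite{MM}. A proof covering $\mu>0$ is given in the Appendix.

\begin{lem}\label{lem:cc}
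If $u_n\neq0$ and $D[u_n]/[u_n]^p\to0$, then there are symmetries $g_n$ such that a subsequence of $g_nu_n$ converges in $\W$ to a ground state.
\end{lem}

\section{Proofs}

We start with an elementary estimate. For $a,b\in\R$ and $0<t<1$ let
\[
\Psi_t(a,b)=|a-tb|^p-(1-t)^{p-1}\big(|a|^p-t|b|^p\big).
\]
If $U$ is a ground state and $|x|<|y|$, then the integrand of $R[v]$ equals
\[
U(x)^p\,\Psi_t\big(v(x),v(y)\big),\qquad t=U(y)/U(x).
\]

\begin{prop}\label{prop:elem}
With constants depending only on $p$,
\begin{equation}\label{twosided}
\Psi_t(a,b)\asymp t\min\Big\{|a-b|^p,\ (1-t)^{p-2}\big(a\fp{p/2}-b\fp{p/2}\big)^2\Big\}.
\end{equation}
If $t$ is fixed, $\eps_n\to0$, $a_n\to a$ and $b_n\to b$, then
\begin{equation}\label{limit}
\eps_n^{-2}\,\Psi_t(1+\eps_na_n,1+\eps_nb_n)\to\tfrac{p(p-1)}2\,t(1-t)^{p-2}(a-b)^2.
\end{equation}
\end{prop}

Estimate \eqref{twosided} is a form of Fischer's inequality \cite[Lemma 3.8]{Fi}, and the expression $(a\fp{p/2}-b\fp{p/2})^2$ is the one in the remainder of \cite{DK}. A short proof is given in the Appendix.

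Suppose that $\Theta:\R\to\R$ satisfies, for all $a,b$,
\begin{equation}\label{Lip}
|\Theta(a)-\Theta(b)|\leq L|a-b|,\qquad\big|\Theta(a)\fp{p/2}-\Theta(b)\fp{p/2}\big|\leq L\big|a\fp{p/2}-b\fp{p/2}\big|.
\end{equation}
Then \eqref{twosided} gives the contraction property
\begin{equation}\label{contr}
\Psi_t\big(\Theta(a),\Theta(b)\big)\leq C(p,L)\,\Psi_t(a,b).
\end{equation}

Until the end of the proof of Lemma~\ref{lem:local}, $U$ is a fixed ground state.

\begin{lem}\label{lem:gsr}
Identity \eqref{gsr} holds whenever $u=Uv\in\W$.
\end{lem}

\begin{proof}
Let $\chi_M$ be the convex $C^1$ function which equals $|a|^p$ on $[-M,M]$ and is affine on each of the two remaining half-lines. The map $(u,U)\mapsto U\chi_M(u/U)$ is Lipschitz and bounded by $C_M|u|$. Hence $U\chi_M(v)\in\W$, and \eqref{EL} gives
\begin{equation}\label{trunc}
[u]^p-\mu\int\frac{U^p\chi_M(v)}{|x|^{sp}}dx-S\int\chi_M(v)\,d\nu=\iint\Big(|\delta u|^p-(\delta U)\fp{p-1}\delta\big(U\chi_M(v)\big)\Big)d\kappa.
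\end{equation}
This proves \eqref{gsr} for bounded $v$.

In general, for $|x|<|y|$ put $a=v(x)$, $b=v(y)$ and $X=(a-tb)/(1-t)$. The integrand on the right of \eqref{trunc} is
\[
U(x)^p(1-t)^{p-1}\big((1-t)|X|^p+t\chi_M(b)-\chi_M(a)\big).
\]
It is nonnegative, because $|X|^p\geq\chi_M(X)$ and $a=(1-t)X+tb$. Letting $M\to\infty$, Fatou's lemma yields ``$\geq$'' in \eqref{gsr}. In particular $R[v]<\infty$.

Now let $v_M$ be $v$ truncated at $\pm M$. Truncation satisfies \eqref{Lip} with $L=1$, so $R[v_M]\to R[v]$ by \eqref{contr} and dominated convergence. Since $[u]\leq\liminf[Uv_M]$, identity \eqref{gsr} for $v_M$ gives ``$\leq$''.
\end{proof}

For $r>1$ we have the familiar estimate
\[
b_r(a,h):=|a+h|^r-|a|^r-ra\fp{r-1}h\asymp(|a|+|h|)^{r-2}h^2.
\]
Thus $\B[u,V]\asymp\iint b_p(\delta V,\delta u-\delta V)\,d\kappa$. By H\"older's inequality and the triangle inequality,
\begin{equation}\label{holder}
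\big([u]+[V]\big)^{p-2}[u-V]^2\leq\B[u,V]\leq[u-V]^p.
\end{equation}
For $w=Uh\in\W$ put $A[w]=E[U+w]-E[U]-\langle E'[U],w\rangle$. By \eqref{EL}, $\langle E'[U],w\rangle=pS\int h\,d\nu$. The definition of $E$ and \eqref{gsr} therefore give two formulas,
\begin{equation}\label{A}
A[w]=\iint b_p(\delta U,\delta w)\,d\kappa-\mu\int\frac{b_p(U,w)}{|x|^{sp}}\,dx=R[1+h]+S\int b_p(1,h)\,d\nu.
\end{equation}
Likewise,
\begin{align}
D[U+w]&=R[1+h]-S\big(\|1+h\|_{L^q(\nu)}^p-\|1+h\|_{L^p(\nu)}^p\big)\label{D1}\\
&=A[w]-S\Big(\|1+h\|_{L^q(\nu)}^p-1-p\int h\,d\nu\Big).\label{D2}
\end{align}

\begin{lem}\label{lem:coer}
Let $w=Uh\in\W$ and $\widetilde w=U\min\{|h|^{2/p},|h|\}$. Then
\[
[\widetilde w]^p\leq C\,A[w]\qquad\text{and}\qquad A[w]\asymp\B[U+w,U],
\]
with constants depending only on $p$ and $\mu/\mathcal C$.
\end{lem}

\begin{proof}
Let $\Theta(a)=\min\{|a-1|^{2/p},|a-1|\}$. This function is Lipschitz, and almost everywhere
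\[
\big|(\Theta^{p/2})'(a)\big|\leq\max\{1,|a-1|\}^{p/2-1}\leq2|a|^{p/2-1}.
\]
So \eqref{Lip} holds with $L=L(p)$. Since $\Theta(a)-a\Theta'(a)$ is bounded, $\widetilde w=U\Theta(1+h)$ is a Lipschitz function of $(w,U)$. As $\widetilde w\leq|w|$, it belongs to $\W$. We also have $\Theta(1+h)^p\asymp b_p(1,h)$. By \eqref{equiv}, \eqref{gsr}, \eqref{contr} and the second formula in \eqref{A},
\[
(1-\mu/\mathcal C)[\widetilde w]^p\leq R[\Theta(1+h)]+S\int\Theta(1+h)^p\,d\nu\leq C\,A[w].
\]
Next, $b_p(U,w)\asymp\widetilde w^{\,p}$. The first formula in \eqref{A} and Hardy's inequality give
\[
A[w]\leq\iint b_p(\delta U,\delta w)\,d\kappa\leq A[w]+C[\widetilde w]^p\leq C'A[w].\qedhere
\]
\end{proof}

We can now compare the deficit with its second variation.

\begin{lem}\label{lem:blow}
Let $w_n\neq0$, $[w_n]\to0$ and $\eps_n=A[w_n]^{1/2}$. Along a subsequence, $w_n/\eps_n\to Uf$ a.e.\ and in $L^1_{loc}$ for some $f\in L^2(\nu)$, and
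\begin{equation}\label{liminf}
\liminf_{n\to\infty}\eps_n^{-2}D[U+w_n]\geq\tfrac p2H[f].
\end{equation}
If $f=0$, then the left side of \eqref{liminf} is positive. For $\mu=0$, both statements also hold with $\frac12\langle D'[U+w_n],w_n\rangle$ in place of $D[U+w_n]$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:coer} and \eqref{holder}, $\eps_n\to0$ and $[w_n]\leq C\eps_n$. Write $w_n=Uh_n$ and $h_n=\eps_nf_n$. Along a subsequence, $Uf_n\to Uf\in\W$ a.e.\ and in $L^1_{loc}$. By \eqref{HS}, $(f_n)$ is bounded in $L^q(\nu)$, so $\int f_n\,d\nu\to m:=\int f\,d\nu$.

Applying \eqref{HS} to $\widetilde w_n$, we obtain
\[
\int_{\{|h_n|\leq1\}}|h_n|^{2q/p}\,d\nu+\int_{\{|h_n|>1\}}|h_n|^q\,d\nu\leq C\eps_n^{2q/p}.
\]
Recall that $q>p$. Hence the second integral is $o(\eps_n^2)$. Moreover, the functions $f_n^2\mathbf 1_{\{|h_n|\leq1\}}$ are bounded in $L^{q/p}(\nu)$, so they are uniformly integrable. They converge a.e.\ to $f^2$, which shows that $f\in L^2(\nu)$.

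Let $\chi$ be a continuous function with $\chi(h)=\chi_0h^2+o(h^2)$ at $0$ and $\chi(h)=O(|h|^q)$ at infinity. By the above and Vitali's theorem,
\begin{equation}\label{vitali}
\eps_n^{-2}\int\chi(h_n)\,d\nu\to\chi_0\int f^2\,d\nu.
\end{equation}
Take $\chi=b_r(1,\cdot)$ with $r\in\{p,q\}$ and expand the power $p/r$. This gives
\begin{equation}\label{norms}
\|1+h_n\|^p_{L^r(\nu)}=1+p\int h_n\,d\nu+\frac p2\,\eps_n^2\Big((r-1)\int f^2d\nu-(r-p)m^2\Big)+o(\eps_n^2).
\end{equation}
By \eqref{limit} and Fatou's lemma, $\liminf\eps_n^{-2}R[1+h_n]\geq\frac{p(p-1)}2Q[f]$. Now \eqref{D1} and \eqref{norms} prove \eqref{liminf}. If $f=0$, then $\eps_n^{-2}D[U+w_n]\to1$ by \eqref{D2}.

Let $\mu=0$. By \eqref{EL}, $\frac1p\langle D'[U+w_n],w_n\rangle=I_n-S\,I_n'$, where
\begin{align*}
I_n&=\iint\big((\delta U+\delta w_n)\fp{p-1}-(\delta U)\fp{p-1}\big)\delta w_n\,d\kappa,\\
I_n'&=\|1+h_n\|_{L^q(\nu)}^{p-q}\int(1+h_n)\fp{q-1}h_n\,d\nu-\int h_n\,d\nu.
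\end{align*}
From \eqref{vitali} and \eqref{norms} we get $\eps_n^{-2}I_n'\to(q-1)\int f^2d\nu-(q-p)m^2$. By convexity $pI_n\geq A[w_n]=\eps_n^2$, which settles the case $f=0$. Fatou's lemma gives
\[
\liminf\eps_n^{-2}I_n\geq(p-1)I,\qquad I=\iint|\delta U|^{p-2}\big(\delta(Uf)\big)^2d\kappa.
\]
It remains to check that $I\geq Q[f]+S\int f^2d\nu$, and we may assume $I<\infty$. Take $w=\tau Uf$ in \eqref{A}, divide by $\tau^2$ and let $\tau\to0$. Dominated convergence in the first formula and Fatou's lemma in the second give the claim.
\end{proof}

Let $\Z=\{f\in L^2(\nu):H[f]=0\}$.

\begin{lem}\label{lem:second}
\begin{itemize}
\item[(a)] If $f$ is bounded and $Q[f]<\infty$, then $Uf\in\W$ and $D[U(1+\eps f)]=\frac p2\eps^2H[f]+o(\eps^2)$.
\item[(b)] $H\geq0$ on $L^2(\nu)$, and $\Z$ is a linear space.
\item[(c)] Suppose that $V_n\in\M$, $V_n\to U$ in $\W$, and $(V_n-U)/t_n\to\varphi$ in the sense of distributions for some $t_n>0$. Then $\varphi\in U\Z$. In particular, $T_U\subset U\Z$.
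\end{itemize}
\end{lem}

\begin{proof}
(a) For $|x|<|y|$ we have $\delta(Uf)=f(x)\,\delta U+U(y)\,\delta f$ and
\[
|U(y)\,\delta f|^p\leq|\delta U|^p+U(x)U(y)|\delta U|^{p-2}(\delta f)^2.
\]
Hence $Uf\in\W$. By Proposition~\ref{prop:elem} and dominated convergence, $\eps^{-2}R[1+\eps f]\to\frac{p(p-1)}2Q[f]$. The expansion follows from \eqref{D1} and Taylor's formula.

(b) Let $Q[f]<\infty$. The truncations $f_M$ satisfy $Q[f_M]\leq Q[f]$ and $\Var_\nu f_M\to\Var_\nu f$, so
\begin{equation}\label{fM}
H[f]\geq\limsup_{M\to\infty}H[f_M].
\end{equation}
The right side is nonnegative by (a). The zero set of a nonnegative quadratic form is a linear space.

(c) We may assume that $\varphi\neq0$, so that $w_n=V_n-U\neq0$ for large $n$. Since $D[V_n]=0$, Lemma~\ref{lem:blow} and (b) give $w_n/\eps_n\to Uf$ with $f\in\Z\setminus\{0\}$. The sequences $w_n/\eps_n$ and $w_n/t_n$ both have nonzero distributional limits, so these limits are proportional. Taking for $V_n$ multiples, dilates and, if $\alpha=\mu=0$, translates of $U$, we get $T_U\subset U\Z$.
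\end{proof}

The following lemma is the heart of the paper.

\begin{lem}\label{lem:radial}
The space of radial functions in $\Z$ has dimension at most two.
\end{lem}

\begin{proof}
We use the variable $m=\nu(B_{|x|})\in(0,1)$, in which $\nu$ becomes Lebesgue measure. For radial $f$,
\[
Q[f]=\int_0^1\int_0^bJ(m,b)\big(f(m)-f(b)\big)^2\,dm\,db,
\]
where, for $m=\nu(B_r)<b=\nu(B_\rho)$,
\begin{equation}\label{J}
J(m,b)=2\,\big(U(r)-U(\rho)\big)^{p-2}\,\big(U(r)U(\rho)\big)^{1-q}\,(r\rho)^\alpha\,k(r,\rho).
\end{equation}
Since $p<2$, every factor is nondecreasing in $r$. By \eqref{k}, $J(\cdot,b)$ is strictly increasing on $(0,b)$. So for $\tau>0$ the set $\{m\in(0,b):J(m,b)>\tau\}$ is an interval with endpoints $a(\tau,b)\in[0,b]$ and $b$, and
\begin{equation}\label{layer}
Q[f]=\int_0^1\int_0^\infty\int_{a(\tau,b)}^b\big(f(m)-f(b)\big)^2\,dm\,d\tau\,db.
\end{equation}

For $f\in L^2(0,1)$ put
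\[
F(m)=\frac1m\int_0^mf,\qquad g=F-f=-mF'.
\]
The function $\int_0^mf^2-mF(m)^2$ tends to $0$ as $m\to0$, and its derivative is $g^2$. Consequently
\begin{equation}\label{var}
\Var_\nu f=\int_0^1g^2,\qquad\int_0^m(f-c)^2=\int_0^mg^2+m\big(F(m)-c\big)^2\quad(c\in\R).
\end{equation}
Take $c=f(b)$ and subtract the cases $m=b$ and $m=a$. We arrive at
\begin{equation}\label{key}
\int_a^b\big(f(m)-f(b)\big)^2dm=\int_a^bg^2+b\,g(b)^2-a\left(g(b)+\int_a^b\frac{g(m)}m\,dm\right)^2,
\end{equation}
where the last term is absent if $a=0$.

Now define
\[
\widehat F(m)=\int_m^1\frac{|g(t)|}t\,dt,\qquad\widehat f=\widehat F-|g|.
\]
By the classical Hardy inequality, $\widehat f\in L^2(0,1)$. We have $(m\widehat F)'=\widehat f$, and $m\widehat F(m)\to0$ as $m\to0$. Thus $\widehat F$ is the running mean of $\widehat f$, and \eqref{var}, \eqref{key} hold for $\widehat f$ with $|g|$ in place of $g$. In view of \eqref{layer},
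\[
\Var_\nu\widehat f=\Var_\nu f,\qquad Q[\widehat f\,]\leq Q[f].
\]

Let $f\in\Z$. Since $H[\widehat f\,]\geq0$, we get $Q[\widehat f\,]=Q[f]<\infty$. By \eqref{key}, for a.e.\ $(\tau,b)$ with $a(\tau,b)>0$, the function $g$ does not change sign on $(a(\tau,b),b)$. Given $0<m_1<m_2<b$, we have $a(\tau,b)\in[m_1,m_2]$ for all $\tau$ in the nonempty interval $(J(m_1,b),J(m_2,b))$. Letting $m_2\to0$ and $b\to1$, we see that $g$ does not change sign on $(0,1)$.

Consider the linear functional $f\mapsto\int_0^1g$ on the radial part of $\Z$. If it vanishes at $f$, then $g=0$, so $f$ is constant by \eqref{var}. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nondeg}]
By Lemma~\ref{lem:second}, it remains to show that $U\Z\subset T_U$. A nonzero function in $L^{p^*}$ cannot be homogeneous, so $U$ and $x\cdot\nabla U$ are linearly independent. By Lemma~\ref{lem:radial}, they span the radial part of $U\Z$.

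We treat nonradial functions by reflection and polarization; for related arguments when $p=2$ see \cite{FLS,FW}. Given a unit vector $e$, let $\bar x=x-2(x\cdot e)e$ and $P=\{x\cdot e>0\}$.

\emph{Case 1: $\alpha=\mu=0$.} Let $f\in\Z$ satisfy $f(\bar x)=-f(x)$, and put $f^\sharp=|f|\sgn(x\cdot e)$. Then $\Var_\nu f^\sharp=\Var_\nu f$, while $Q[f]-Q[f^\sharp]$ equals
\[
4\int_P\int_PU(x)U(y)|\delta U|^{p-2}\big(|f(x)f(y)|-f(x)f(y)\big)\left(\frac1{|x-y|^{d+sp}}-\frac1{|x-\bar y|^{d+sp}}\right)dy\,dx.
\]
The last factor is positive and $H[f^\sharp]\geq0$, so $f$ does not change sign in $P$. Hence $f\mapsto\int_Pf\,d\nu$ is injective on the space of such odd functions. This space is therefore spanned by $f_e=\partial_eU/U$.

Now let $f\in\Z$ be orthogonal in $L^2(\nu)$ to all $\partial_iU/U$. For each $e$, the function $f(x)-f(\bar x)$ is a multiple of $f_e$ and is orthogonal to $f_e$, so it vanishes. Thus $f$ is radial.

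\emph{Case 2: $\alpha>0$ or $\mu>0$.} Let first $f$ be bounded with $Q[f]<\infty$, and fix $\tau>0$. For small $\eps>0$ put $u=U(1+\eps f)>0$ and $P_\eps=\{x\cdot e>\tau\eps\}$. Let $\sigma x=\bar x+2\tau\eps e$ be the reflection in $\partial P_\eps$. Define $u^\sigma=\min\{u,u\circ\sigma\}$ on $P_\eps$, and $u^\sigma=\max\{u,u\circ\sigma\}$ elsewhere.

We have $[u^\sigma]\leq[u]$. Indeed, for $x,y\in P_\eps$, the sum of $|\delta u|^p$ over the four pairs in $\{x,\sigma x\}\times\{y,\sigma y\}$ is unchanged. By convexity, the sum over the two pairs $(x,y)$ and $(\sigma x,\sigma y)$, which carry the larger kernel, does not increase.

For $(r,\theta)=(p,sp)$ and $(r,\theta)=(q,\alpha)$ let
\[
G_{r,\theta}=\int\frac{(u^\sigma)^r-u^r}{|x|^\theta}\,dx=\int_{P_\eps}\big(u(x)^r-u(\sigma x)^r\big)_+\big(|\sigma x|^{-\theta}-|x|^{-\theta}\big)\,dx\geq0.
\]
Then $S\,N[u]^p\leq S\,N[u^\sigma]^p\leq E[u^\sigma]\leq E[u]$, so both $N[u]$ and $N[u^\sigma]$ tend to $1$ as $\eps\to0$. It follows that
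\begin{equation}\label{gain}
D[u]\geq D[u]-D[u^\sigma]\geq\mu\,G_{p,sp}+\big(Sp/q+o(1)\big)G_{q,\alpha}.
\end{equation}
We have $|\sigma x|=|x|-2\tau\eps\,x\cdot e/|x|+O(\eps^2)$. The monotone profile of $U$ has a finite derivative $U'$ almost everywhere, and $f(\sigma x)\to f(\bar x)$ a.e.\ along a sequence $\eps\to0$. Along this sequence, for a.e.\ $x\in P$,
\[
\frac{u(x)-u(\sigma x)}\eps\to U(x)\big(f(x)-f(\bar x)\big)-2\tau|U'(|x|)|\,\frac{x\cdot e}{|x|}.
\]
Divide \eqref{gain} by $\eps^2$. Lemma~\ref{lem:second}(a) and Fatou's lemma give
\begin{equation}\label{pol}
H[f]\geq4\tau\int_P\Big(U(x)\big(f(x)-f(\bar x)\big)-2\tau|U'(|x|)|\Big)_+\,\omega(x)\,dx,
\end{equation}
where
\[
\omega(x)=\left(sp\,\mu\frac{U^{p-1}}{|x|^{sp}}+\alpha S\frac{U^{q-1}}{|x|^\alpha}\right)\frac{x\cdot e}{|x|^2}>0\quad\text{on }P.
\]
By \eqref{fM} and Fatou's lemma, \eqref{pol} extends to all $f\in L^2(\nu)$. If $f\in\Z$, the integral vanishes for every $\tau>0$, so $f(x)\leq f(\bar x)$ a.e.\ in $P$. Replacing $e$ by $-e$ gives equality. Since $e$ is arbitrary, $f$ is radial.
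\end{proof}

\begin{lem}\label{lem:local}
Let $u_n\to U$ in $\W$. Then there are symmetries $g_n$ and $c>0$ such that $w_n=g_nu_n-U\to0$ in $\W$ and, for large $n$,
\[
D[g_nu_n]\geq c\,\B[g_nu_n,U].
\]
If $\mu=0$, then also $\langle D'[g_nu_n],w_n\rangle\geq c\,\B[g_nu_n,U]$ for large $n$.
\end{lem}

\begin{proof}
Let $(Z_i)$ be the basis of $T_U$ formed by $U$, $x\cdot\nabla U$ and, if $\alpha=\mu=0$, the partial derivatives of $U$. Choose $\zeta_j\in C_c^\infty(\R^d)$ such that $(\int Z_i\zeta_j\,dx)_{i,j}$ is the identity matrix. Write $g_\theta$ for the symmetry with parameters $\theta$, and let $\theta_0$ correspond to the identity. The map
\[
(\theta,u)\mapsto\left(\int(g_\theta u-U)\zeta_j\,dx\right)_j
\]
is of class $C^1$, because a change of variables moves the parameters onto $\zeta_j$. It vanishes at $(\theta_0,U)$, and its derivative in $\theta$ there is the identity. By the implicit function theorem, there are $\theta_n\to\theta_0$ such that $w_n=g_{\theta_n}u_n-U$ satisfies $\int w_n\zeta_j\,dx=0$ for all $j$ and large $n$. Symmetries act strongly continuously on $\W$, so $w_n\to0$.

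Suppose that one of the two inequalities fails for every $c>0$. Then, along a subsequence, $w_n\neq0$ and its left side is at most $o(A[w_n])$, by Lemma~\ref{lem:coer}. Lemma~\ref{lem:blow} produces $f\neq0$ with $H[f]\leq0$ and $\int Uf\zeta_j\,dx=0$ for all $j$. By Theorem~\ref{thm:nondeg}, $Uf\in T_U$, and so $f=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $V\in\M$. Then $D[V]=0$ and $D'[V]=0$. Since $[u]^p-D[u]$ is a convex functional,
\[
D[u]\leq\iint b_p(\delta V,\delta u-\delta V)\,d\kappa\leq C(p)\,\B[u,V].
\]

If the lower bound in \eqref{main1} fails, there are $u_n$ with $D[u_n]<\frac1n\inf_{V\in\M}\B[u_n,V]$. This inequality is invariant under symmetries. Taking $V=0$, we see that $D[u_n]/[u_n]^p\to0$. By Lemma~\ref{lem:cc} we may assume that $u_n$ converges to a ground state, and this contradicts Lemma~\ref{lem:local}.

By \eqref{holder}, $\B[u,V]\geq\rho^2(2[u]+\rho)^{p-2}$ with $\rho=[u-V]$. The right side increases with $\rho$, and $\dist(u,\M)\leq[u]$. This gives \eqref{main2}.

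Suppose that $V_n\in\M\setminus\{0\}$ lie in distinct orbits. By Lemmas~\ref{lem:cc} and~\ref{lem:local}, along a subsequence $\B[g_nV_n,U]=0$ for one ground state $U$. Hence $g_nV_n=U$ for infinitely many $n$, which is impossible. So there are finitely many orbits.

Finally, fix a ground state $U$. The functions $\min\{U,t\}$, $t>0$, span an infinite-dimensional space, so one of them, say $\varphi$, is not in $T_U$. As $|\delta\varphi|\leq|\delta U|$, the upper bound in \eqref{main1} gives $D[U+\eps\varphi]\leq C\eps^2$. On the other hand,
\[
\liminf_{\eps\to0^+}\eps^{-1}\dist(U+\eps\varphi,\M)>0,
\]
since otherwise Lemma~\ref{lem:second}(c) would give $\varphi\in U\Z=T_U$. Hence \eqref{main2} fails for every exponent below $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eq}]
If the theorem is false, there are $u_n$ with $D[u_n]/[u_n]^p\to0$ and
\[
\dist(u_n,\M)>n\,[u_n]^{2-p}\|D'[u_n]\|.
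\]
Both conditions are invariant under symmetries. By Lemmas~\ref{lem:cc} and~\ref{lem:local} and by \eqref{holder}, we may assume that $u_n=U+w_n$ with $w_n\to0$ and $\langle D'[u_n],w_n\rangle\geq c[w_n]^2$. Then $\dist(u_n,\M)\leq[w_n]\leq c^{-1}\|D'[u_n]\|$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BL}]
By scaling we may assume that $|\Omega|=|B_1|$. Put $\beta=d/r>\gamma$. By \cite[Theorem 1.1]{MM}, every ground state satisfies $U(x)\asymp|x|^{-\beta}$ for $|x|\geq1$. Since $U\leq C|x|^{-\gamma}$, the upper bound holds for all $x$.

Let $V\in\M\setminus\{0\}$. By Theorem~\ref{thm:main}, $V^*=a\,U(\cdot/\lambda)$ with $a,\lambda>0$ and $U$ from a fixed finite set of ground states. We claim that
\begin{equation}\label{tail}
\|V\mathbf 1_\Omega\|_{r,\infty}\leq\|V^*\mathbf 1_{B_1}\|_{r,\infty}\leq C\|V^*\|_{L^{p^*}(B_1^c)}\leq C\|V\|_{L^{p^*}(\Omega^c)}.
\end{equation}
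Only the middle inequality needs a proof. If $\lambda\leq1$, then $\|V^*\|_{r,\infty}\leq Ca\lambda^\beta$ and $\|V^*\|_{L^{p^*}(B_1^c)}\geq ca\lambda^\beta$. If $\lambda>1$, then $\|V^*\mathbf 1_{B_1}\|_{r,\infty}\leq C\|V\|_{p^*}$ because $r<p^*$, and $\|V^*\|_{L^{p^*}(B_1^c)}\geq c\|V\|_{p^*}$.

Write $u=V(1+h)$ and $\widetilde w=|V|\min\{|h|^{2/p},|h|\}$. After applying a symmetry, Lemma~\ref{lem:coer} and Sobolev's inequality give $\|\widetilde w\|_{p^*}^p\leq C\B[u,V]$. We have $|u|\leq2|V|+\widetilde w$, and $\widetilde w=|V|$ outside $\Omega$. By \eqref{tail} and H\"older's inequality,
\[
\|u\|_{r,\infty}^p\leq C\|\widetilde w\|_{p^*}^p\leq C'\B[u,V].
\]
For $V=0$ the resulting bound follows directly from the inequalities of H\"older and Sobolev. It remains to take the infimum over $V$ and use \eqref{main1}.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Proposition \ref{prop:elem}]
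We may assume that $a\neq b$. Let $X=(a-tb)/(1-t)$ and $\phi(\tau)=|(1-\tau)X+\tau b|^p$. Then
\[
\Psi_t(a,b)=(1-t)^{p-1}\big((1-t)\phi(0)+t\phi(1)-\phi(t)\big).
\]
The bracket equals $\int_0^1G(t,\tau)\phi''(\tau)\,d\tau$, where $G(t,\tau)=\min\{t,\tau\}(1-\max\{t,\tau\})$. Since $X-b=(a-b)/(1-t)$, we get
\[
\Psi_t(a,b)=p(p-1)(1-t)^{p-3}(a-b)^2\int_0^1G(t,\tau)\,|(1-\tau)X+\tau b|^{p-2}\,d\tau.
\]
As $\int_0^1G(t,\tau)\,d\tau=t(1-t)/2$, this proves \eqref{limit}. It also shows that the last integral is at least $\frac12t(1-t)(|X|+|b|)^{p-2}$. For the matching upper bound we use $G\leq t(1-t)$ and the elementary estimate
\begin{equation}\label{segment}
\int_0^1|(1-\tau)X+\tau b|^{\ell}\,d\tau\asymp(|X|+|b|)^\ell,\qquad\ell>-1.
\end{equation}
Next,
\[
(1-t)(|X|+|b|)\asymp|a-b|+(1-t)|b|\asymp\max\big\{|a-b|,(1-t)(|a|+|b|)\big\}.
\]
Therefore
\[
\Psi_t(a,b)\asymp t(a-b)^2\max\big\{|a-b|,(1-t)(|a|+|b|)\big\}^{p-2}.
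\]
This is \eqref{twosided}, because \eqref{segment} with $\ell=p/2-1$ gives $(a\fp{p/2}-b\fp{p/2})^2\asymp(a-b)^2(|a|+|b|)^{p-2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cc}]
Normalise $N[u_n]=1$. By \eqref{equiv}, $[u_n]$ is bounded and $E[u_n]\to S$. We pass to subsequences without comment.

Suppose first that $u_n\to u\neq0$ a.e. The Brezis--Lieb lemma \cite[Theorem 1.9]{LL} gives
\[
S=E[u]+E[u_n-u]+o(1),\qquad1=N[u]^q+N[u_n-u]^q+o(1).
\]
By \eqref{HS}, $1\geq N[u]^p+(1-N[u]^q)^{p/q}$. As $p<q$, this forces $N[u]=1$. Hence $E[u_n-u]\to0$ and $u\in\M$, and Lemma~\ref{lem:gs} finishes the proof. So it suffices to find a nonzero a.e.\ limit.

By \eqref{refined}, after replacing $u_n$ with $\lambda_n^\gamma u_n(\lambda_n\,\cdot)$ we have $u_n^*\geq2c$ on $B_1$, for some $c>0$.

Let $\alpha=\mu=0$. The functions $v_n=\min\{(|u_n|-c)_+,c\}$ are bounded in $W^{s,p}(\R^d)$ and equal $c$ on sets of measure at least $|B_1|$. Summing the Sobolev inequalities on the unit lattice cubes $K$, we get
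\[
c^{p^*}|B_1|\leq\int v_n^{p^*}dx\leq C\,\|v_n\|^p_{W^{s,p}(\R^d)}\,\sup_K\|v_n\|_{L^{p^*}(K)}^{p^*-p}.
\]
Since $0\leq v_n\leq c$, suitable translates of $u_n$ have a nonzero a.e.\ limit.

In the remaining cases put $(r,\theta)=(q,\alpha)$ if $\alpha>0$, and $(r,\theta)=(p,sp)$ if $\alpha=0<\mu$. We have
\[
S\leq S\,N[u_n^*]^p\leq E[u_n^*]\leq E[u_n]-\mu\int\frac{(u_n^*)^p-|u_n|^p}{|x|^{sp}}\,dx\leq E[u_n]\to S.
\]
By the first part of the proof, $u_n^*$ converges in $\W$ to a nonzero function. The last display then shows that $\int|u_n|^r|x|^{-\theta}dx$ has a positive limit.

Suppose that $u_n\to0$ a.e. For each $t>0$ the sets $\{|u_n|>t\}$ have bounded measure, and $0<\theta<d$, so
\[
\psi_n(t):=\int_{\{|u_n|>t\}}|x|^{-\theta}\,dx\to0.
\]
The functions $\psi_n$ are dominated by the corresponding functions for $u_n^*$, which converge in $L^1(t^{r-1}dt)$. Hence $\int|u_n|^r|x|^{-\theta}dx=r\int_0^\infty\psi_n(t)\,t^{r-1}dt\to0$, a contradiction.
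\end{proof}

\end{document}
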